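\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{Instability of Energy-Minimizing Solitons in $H^s$, $0\le s<\frac12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a soliton which is orbitally stable in the energy space can be unstable in $L^2$, although the flow is globally well-posed in $L^2$. This happens for a generic $C^1$-small perturbation of every focusing $L^2$-subcritical power NLS on the line, including the integrable cubic one. A disturbance that is arbitrarily small in $H^s$, $s<\frac12$, can accelerate the ground state to any prescribed velocity. We also prove that ground states of $L^2$-subcritical equations, in every dimension, are stable for all time in $H^s$, $0\le s<1$, among data of bounded variance.
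\end{abstract}

\maketitle

\section{Introduction}

This paper concerns solitons under perturbations that are small only in a norm weaker than the energy norm. We work with the nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\tfrac12\Delta u+F(u)=0,\qquad F(u)=f(|u|^2)u,\qquad x\in\R^d,
\end{equation}
with $f$ real. We identify $F$ with its restriction to $[0,\infty)$, put $F^*(y)=\sup_{0<y'\le y}|F(y')|/y'$, and assume for some $1<p<1+\frac4d$ that
\begin{equation}\label{H}
F\in C^1,\quad F(0)=F'(0)=0,\quad |F'(y)|\lesssim 1+y^{p-1},\quad \int_0^1F^*(y)\frac{dy}y<\infty .
\end{equation}
The model is $F(u)=|u|^{p-1}u$. The equation is globally well-posed in $L^2$ and in $H^1$ (see \cite{C}). With $g(\rho)=\int_0^\rho f$, the mass and energy
$$M(u)=\int|u|^2dx,\qquad E(u)=\int\tfrac12|\nabla u|^2-g(|u|^2)\,dx$$
are conserved. The set $\Sigma$ of ground states of mass $M_0$ consists of the minimizers of $E$ on $\{M=M_0\}$. Write $E_0$ for the infimum. For the model nonlinearity, and many others, Cazenave and Lions \cite{CL} proved:
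\begin{itemize}
\item[(C)] If $M(u_n)\to M_0$ and $\limsup E(u_n)\le E_0$, then a subsequence of translates of $u_n$ converges in $H^1$ to an element of $\Sigma$.
\end{itemize}
This makes $\Sigma$ orbitally stable in $H^1$; see also Weinstein \cite{W1,W2}. The corresponding theorem for KdV is due to Benjamin and Bona \cite{Be,Bo}.

Does the stability survive in $H^s$, $0\le s<1$, where the flow is still defined but the energy is not? For the cubic NLS on the line, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT1} showed that the distance to $\Sigma$ grows at most like $t^{1-s+\epsilon}$ while it is small. They obtained weaker polynomial bounds for other powers in \cite{CKSTT2}, and Raynor and Staffilani \cite{RS} obtained the rate $t^{1-s+\epsilon}$ for KdV. These papers leave open whether any growth occurs. In the cases settled since, it does not. KdV solitons are stable in $L^2$ \cite{MV} and in $H^{-1}$ \cite{BK,KV}, quartic gKdV solitons are stable in a critical space \cite{KM}, and cubic NLS solitons are stable in $L^2$ \cite{MP} and in $H^s$ for $s>-\frac12$ \cite{KT}. The two NLS results use complete integrability.

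We show that the answer is in general negative. Let $d=1$ and $1<p<5$. Let $\cX$ be the Banach space of real $P\in C^1([0,\infty))$ with $P(0)=P'(0)=0$, $P=0$ on $[1,\infty)$, and
$$\|P\|_\cX=\|P'\|_\infty+\int_0^1P^*(y)\frac{dy}y<\infty .$$
Set $F_P(y)=y^p+P(y)$. For $P$ in a small ball $\mathcal B=\{\|P\|_\cX<\epsilon_0\}$, the equation
\begin{equation}\label{ode}
\tfrac12Q''-\tfrac12Q+F_P(Q)=0
\end{equation}
has a positive even solution $Q_P\in H^1$. Property (C) holds at its mass, with $\Sigma_P=\{e^{i\theta}Q_P(\cdot-y)\}$ (Lemma \ref{ground}). So all these solitons are stable in $H^1$. Our main result is:

\begin{theorem}\label{main}
There is a dense $G_\delta$ set of $P\in\mathcal B$ for which the following holds. For all $0\le s<\frac12$, $v\in\R$ and $\sigma>0$, there are a Schwartz function $u_0$ and a time $t>0$ such that the solution of \eqref{nls} with $F=F_P$ and $u(0)=u_0$ satisfies
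$$\|u_0-Q_P\|_{H^s}<\sigma,\qquad \dist_{L^2}(u(t),e^{ivx}\Sigma_P)<\sigma .$$
In particular $\Sigma_P$ is orbitally unstable in $H^s$ for every $0\le s<\frac12$.
\end{theorem}

Thus the soliton itself is changed: it starts at rest and ends with velocity $v$. Taking $p=3$, the $L^2$ stability in \cite{MP,KT} is destroyed by arbitrarily small changes of the nonlinearity. We know of no earlier example of an energy-minimizing NLS ground state that is unstable under a globally well-posed $L^2$ flow.

The disturbances in Theorem \ref{main} arrive from very far away. Our second result shows that they must. It covers every subcritical pure power in every dimension.

\begin{theorem}\label{stable}
Let $d\ge1$, $0\le s<1$, and let $F$ satisfy \eqref{H}.
\begin{enumerate}
\item If $\|u_0\|_{H^s}+\|xu_0\|_2\le R_0$, then $\sup_{t\in\R}\|u(t)\|_{H^s}\le C(R_0)$.
\item Suppose {\rm(C)} holds. For all $R_0,\epsilon>0$ there is $\sigma>0$ such that $\dist_{H^s}(u_0,\Sigma)<\sigma$ and $\|xu_0\|_2\le R_0$ imply $\dist_{H^s}(u(t),\Sigma)<\epsilon$ for all $t\in\R$.
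\end{enumerate}
\end{theorem}

The mechanism behind Theorem \ref{main} is radiation pressure. A wave of frequency $N$ and mass $1/N$ carries momentum of size one. Usually a soliton is almost transparent to it. However, a tiny oscillation of $F$ near $0$ imprints a long grating on the tail of the soliton, and this grating reflects a fixed fraction of the wave. The resonance involved is the one behind the potentials of von Neumann and Wigner \cite{NW}. Radiation pressure on solitons has been computed formally and numerically in the physics literature; see \cite{FLR,RP}. Our main task is to justify it, for a wave of amplitude $a$, over a time of order $a^{-2}$ and without assumptions on internal modes or threshold resonances. As in \cite{CKSTT1,RS}, we use an almost conserved Lyapunov functional. Its increments are controlled by a local smoothing estimate for high \emph{time} frequencies.

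Theorem \ref{stable} rests on the almost monotonicity of the pseudoconformal energy of Ginibre and Velo \cite{GV}. The proof uses a virial weight optimized against the solution. It is inspired by the convex weights of Graf and Derezi\'nski \cite{G,D} in $N$-body scattering, and by the monotonicity formulas of Martel, Merle and Tsai \cite{MMT}.

Two questions are not settled here. Our construction uses the freedom that the $C^1$ topology gives near $u=0$, so it does not decide $L^2$ stability for an exact non-integrable power when the variance is unrestricted. It also stops at $s=\frac12$, where the momentum becomes continuous.

Section 2 fixes notation and collects known facts. In Section 3 we compute the force that a plane wave exerts on a soliton. In Section 4 we show that this force governs a true solution, and in Section 5 we build the grating and prove Theorem \ref{main}. Section 6, which is independent of Sections 3--5, proves Theorem \ref{stable}.

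\section{Notation and Set-Up}

We write $\la x\ra=(1+|x|^2)^{1/2}$, $\la u,w\ra=\re\int u\bar w$ and $\hat h(\xi)=\int e^{-ix\xi}h\,dx$. Derivatives $D^jF$ are real derivatives on $\mathbb C=\R^2$. Since $F$ is a gradient, the forms $\la D^jF(u)(\cdot,\dots,\cdot),\cdot\ra$ are symmetric.

We use the following parts of the Cauchy theory under \eqref{H}; see \cite[Chapters 4 and 6]{C}. On bounded sets of $L^2$ and bounded time intervals, the solution map is bounded and Lipschitz into $C_tL^2_x\cap L^{2+4/d}_{t,x}$. By the same Strichartz estimates, the solution depends continuously on $P\in\cX$. The class $\{u\in H^1:xu\in L^2\}$ is preserved, and the local conservation laws for mass and momentum hold in it. If $d=1$ and $F$ is smooth, the Schwartz class is preserved.

Until the end of Section 5, $d=1$, $F=F_P$ and $Q=Q_P$. The Lyapunov functional is $S=\frac12E+\frac14M$, so that $S'(u)=-\frac12u''+\frac12u-F(u)$. Its Hessian at $Q$ is
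$$L=-\tfrac12\p_x^2+\tfrac12-\cV,\qquad \cV w=DF(Q)w=V_1w+V_2\bar w,\qquad V_{1,2}=\tfrac12\big(F'(Q)\pm f(Q^2)\big).$$

\begin{lemma}\label{ground}
If $\epsilon_0$ is small and $P\in\mathcal B$, then \eqref{ode} has exactly one real even solution $Q=Q_P$ in a fixed $H^1$ neighborhood of $Q_0$. It is positive, decreases strictly on $(0,\infty)$, and depends continuously on $P$. Moreover $\ker L=\mathrm{span}\{iQ,Q'\}$,
\begin{equation}\label{coer}
\|w\|_{H^1}^2\le C\la Lw,w\ra+C'\la w,Q\ra^2\qquad\text{if }\la w,iQ\ra=\la w,Q'\ra=0,
\end{equation}
and {\rm(C)} holds at mass $M(Q_P)$ with $\Sigma=\Sigma_P$.
\end{lemma}

\begin{proof}
For $P=0$ these facts are in \cite{CL,W1,W2}. The implicit function theorem gives $Q_P$. By the first integral $Q'^2=Q^2-2g(Q^2)$ and ODE uniqueness, $Q$ has no zero. It has no second critical point, since it is not periodic. On real and on imaginary functions, $L$ is a scalar Schr\"odinger operator, whose kernel has dimension at most one. Inequality \eqref{coer} persists because $V_1,V_2$ change little in $L^\infty$ and $Q$ changes little in $H^1$.

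Let $M(u)=M(Q)$, with $u$ near $\Sigma_P$. Up to symmetries, $u=Q+w$ with $w$ as in \eqref{coer} and $2\la w,Q\ra=-\|w\|_2^2$. Hence $E(u)-E(Q)\gtrsim\dist_{H^1}(u,\Sigma_P)^2$ in a neighborhood of $\Sigma_P$ whose size is independent of $\epsilon_0$. The perturbation $P$ changes $E$ by at most $\epsilon_0M$. So if $M(u)=M(Q)$ and $E(u)\le E(Q)+\epsilon_0$, then $u$ nearly minimizes the unperturbed problem, and therefore lies in this neighborhood. This proves (C).
\end{proof}

In the next two sections we fix $v>0$ and $C_0\ge1$, and make the following assumption.
\begin{itemize}
\item[(A)] $P\in\mathcal B$, and $F$ is smooth and vanishes near $0$. For some $0<r<1$ and $N\ge(v+2)/r$,
$$|V_1|+|V_2|\le C_0m,\qquad |Q|+|Q'|\le C_0\la x\ra^{-2},\qquad m(x):=\la x\ra^{-2}+\frac rN\Big\la\frac x{N^2}\Big\ra^{-2}.$$
\end{itemize}
Then $Q$ is Schwartz, and $V_1,V_2$ are smooth and compactly supported. Note that
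\begin{equation}\label{m}
m\le2,\qquad \int m\le2\pi rN,\qquad m(x+x')\le2\la x'\ra^2m(x).
\end{equation}
In those sections $C$ denotes constants depending only on $C_0$ and $p$, and $r$ is small in terms of such constants. The constants in $\lesssim$ and $O(\cdot)$ may depend on $F$, $r$, $N$ and $v$, but never on the amplitude $a$ or on time.

\section{A First Pass: The Force on a Soliton}

Put $\Omega=\frac12(N^2+1)$. For expressions that are polynomial in a complex amplitude $\zeta$ and its conjugate, let $\p_t^0$ be the time derivative computed with the rule $\dot\zeta=-i\Omega\zeta$. For $n=1,2$ let $N_n=(2n\Omega-1)^{1/2}$ and $\kappa_n=(2n\Omega+1)^{1/2}$, so that $N_1=N$.

We call $\zeta^n\phi_1+\bar\zeta^n\bar\phi_2$ \emph{outgoing} if $\phi_2$ is Schwartz and $\phi_1$ is smooth and agrees, at each end of the line, with a multiple of $e^{iN_n|x|}$ up to a Schwartz function.

\begin{prop}\label{force}
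Assume {\rm(A)} with $r$ small. There is a solution $\psi_1=\zeta\phi_1+\bar\zeta\bar\phi_2$ of $(i\p_t^0-L)\psi_1=0$ such that $\psi_1-\zeta e^{iNx}$ is outgoing. For $x\ll0$ we have $\phi_1=e^{iNx}+Re^{-iNx}$, where
\begin{equation}\label{born}
\Big|R-\frac iN\int e^{2iNx}V_1\,dx\Big|\le Cr^2 .
\end{equation}
There are also an outgoing $\psi_2$ with $n=2$ and a Schwartz function $\psi_0$ such that $\Psi=\psi_1+\psi_2+|\zeta|^2\psi_0$ satisfies
\begin{equation}\label{Psi}
(i\p_t^0-L)\Psi+\tfrac12D^2F(Q)(\psi_1,\psi_1)=\gamma|\zeta|^2xQ,\qquad \gamma=\frac{2N^2|R|^2}{M(Q)} .
\end{equation}
\end{prop}

The quantity $\gamma|\zeta|^2$ will be the acceleration of the soliton.

\begin{proof}
For $h_1,h_2\in C_c^\infty$, we solve $(i\p_t^0-L)(\zeta^n\phi_1+\bar\zeta^n\bar\phi_2)=-\zeta^nh_1-\bar\zeta^n\bar h_2$ through the system
\begin{align*}
\phi_1&=\phi^{\rm in}+\tfrac i{N_n}e^{iN_n|\cdot|}*(V_1\phi_1+V_2\phi_2+h_1),\\
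\phi_2&=\tfrac1{\kappa_n}e^{-\kappa_n|\cdot|}*(V_1\phi_2+V_2\phi_1+h_2).
\end{align*}
By \eqref{m}, the linear map on the right has norm at most $Cr$ on $L^\infty\times L^\infty$. Taking $n=1$, $\phi^{\rm in}=e^{iNx}$ and $h_j=0$ gives $\psi_1$ and \eqref{born}. Write
$$\tfrac12D^2F(Q)(\psi_1,\psi_1)=|\zeta|^2h_0+\zeta^2h_1+\bar\zeta^2\bar h_2 .$$
Taking $n=2$ and $\phi^{\rm in}=0$ gives $\psi_2$. It remains to solve $L\psi_0=h_0-\gamma xQ$. There is a Schwartz solution if the right side is orthogonal to $iQ$ and $Q'$.

The components of $\psi_1$ satisfy
$$\phi_1''+N^2\phi_1=-2(V_1\phi_1+V_2\phi_2),\qquad \phi_2''-\kappa_1^2\phi_2=-2(V_1\phi_2+V_2\phi_1).$$
Gauge invariance gives $D^2F(Q)(iQ,w)=2iV_2\bar w$. By symmetry of the trilinear form, $\la h_0,iQ\ra=2\int V_2\im(\phi_1\bar\phi_2)$. This vanishes, as one sees by integrating the second equation against $\bar\phi_2$.

In the same way,
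$$\la h_0,Q'\ra=\frac12\int V_1'(|\phi_1|^2+|\phi_2|^2)+2V_2'\re(\phi_1\bar\phi_2)
=\frac14\Big[|\phi_1'|^2+N^2|\phi_1|^2+|\phi_2'|^2-\kappa_1^2|\phi_2|^2\Big]_{-\infty}^{+\infty}.$$
The current $\im(\bar\phi_1\phi_1'+\bar\phi_2\phi_2')$ is constant, so $|\phi_1|^2=1-|R|^2$ near $+\infty$. Thus $\la h_0,Q'\ra=-N^2|R|^2$. Since $\la xQ,Q'\ra=-\frac12M(Q)$ and $\la xQ,iQ\ra=0$, both conditions hold.
\end{proof}

\section{A Second Pass: Accelerating the Soliton}

We now produce true solutions that obey this force law.

\begin{prop}\label{accel}
Assume {\rm(A)} with $r$ small, and suppose $R\ne0$. For small $a>0$ there are Schwartz solutions $u_a$ and times $T_a>0$ such that, for $0\le s\le1$,
$$\limsup_{a\to0}\Big(\|u_a(0)-Q\|_{H^s}^2+\dist_{L^2}(u_a(T_a),e^{ivx}\Sigma_P)^2\Big)\le\frac{C(v+1)N^{2s-1}}{|R|^2}.$$
\end{prop}

We first describe the solution and its decomposition.

\medskip\noindent\emph{The frame.} Given real functions $\theta,y,c$ of $t$, let $\Gamma(t)h=e^{i\theta+ic(x-y)}h(x-y)$. Then
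\begin{gather*}
\cD:=\Gamma^{-1}(i\p_t+\tfrac12\p_x^2)\Gamma=i\p_t+\tfrac12\p_x^2-\tfrac12-\cM,\qquad \cM=i\alpha\p_x+\beta+\dot cx,\\
\alpha=\dot y-c,\qquad \beta=\dot\theta-c\alpha-\tfrac12(1+c^2).
\end{gather*}

\noindent\emph{The incoming wave.} Set
$$t_0=a^{-2},\qquad \nu(t)=\frac1{t_0-t},\qquad T_a=t_0(1-e^{-v/N}),\qquad A^2=\frac N\gamma=\frac{M(Q)}{2N|R|^2}.$$
Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-1,v+1]$ and supported in $[-2,v+2]$. The free wave
$$z(t,x)=\frac{Ae^{-i\pi/4}}{\sqrt{2\pi}}\int\chi(\xi-N)e^{i(x-Nt_0)\xi+i(t_0-t)\xi^2/2}d\xi$$
satisfies
\begin{equation}\label{fuel}
\|z(t)\|_{H^s}^2\le C(v+1)N^{2s-1}|R|^{-2},\qquad \|z(t)\|_\infty\lesssim a\quad(t\le T_a).
\end{equation}
With $\chi$ replaced by $1$ it would equal $A\nu^{1/2}e^{-i\nu(x-Nt_0)^2/2}$. We tie $c$ to $y$ so that the soliton always sees the frequency $N$:
$$c=(Nt_0-y)\nu-N,\qquad \zeta=A\nu^{1/2}e^{-i\theta-i\nu(y-Nt_0)^2/2}.$$
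Then $|\zeta|\sim a$, and direct computation gives
\begin{equation}\label{zeta}
\dot c=(N-\alpha)\nu=\gamma|\zeta|^2-\alpha\nu,\qquad \dot\zeta=\big(-i\Omega+i(N\alpha-\beta)+\tfrac12\nu\big)\zeta .
\end{equation}
While $-\frac12\le c\le v+\frac12$, non-stationary phase shows that, in $C^1$ on compact sets,
\begin{equation}\label{inc}
\Gamma^{-1}z=\zeta e^{iNx-i\nu x^2/2}+O(a^{10}).
\end{equation}

\noindent\emph{The outgoing waves.} Fix $\chi_0\in C_c^\infty(-1,1)$ with $\chi_0(0)=1$. Let $0<\kappa<1$ be a number independent of $a$, to be chosen in Claim \ref{forcing}. Put $\hat k_n(\xi)=\sum_\pm c_{n,\pm}\chi_0((\xi\mp N_n)/\kappa)$ and
$$o_n=\tfrac i{N_n}e^{iN_n|\cdot|}*k_n=i\int_0^\infty e^{i\tau N_n^2/2}e^{i\tau\p_x^2/2}k_n\,d\tau .$$
At $\pm\infty$, $o_n$ behaves like $iN_n^{-1}c_{n,\pm}e^{iN_n|x|}$. So we can choose $c_{n,\pm}$, independently of $\kappa$, such that
$$\Psi=\zeta e^{iNx}+\zeta o_1+\zeta^2o_2+\Psi^{\rm loc},$$
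where $\Psi^{\rm loc}$ has terms of degree one and two in $(\zeta,\bar\zeta)$, with Schwartz coefficients. The waves actually emitted depend on the past motion of the soliton. We set $\theta(0)=y(0)=0$, prescribe $\alpha=\beta=0$ for $t<0$, and define
\begin{equation}\label{Zn}
\begin{gathered}
Z_n(t)=i\,\Gamma(t)^{-1}\int_{-a^{-1/2}}^te^{i(t-t')\p_x^2/2}\,\zeta(t')^n\,\Gamma(t')k_n\,dt',\\
Z=\Gamma^{-1}z+Z_1+Z_2+\Psi^{\rm loc}.
\end{gathered}
\end{equation}
Thus $\cD Z_n=-\zeta^nk_n$, and $\|Z(0)-z(0)\|_{H^1}\lesssim a^{1/2}$.

\medskip\noindent\emph{The decomposition.} Let $u=u_a$ be the solution with the Schwartz datum $Q+Z(0)$. For $t\ge0$ we determine $\theta$ and $y$ by
\begin{equation}\label{dec}
u=\Gamma(Q+Z+w),\qquad \la w,iQ\ra=\la w,Q'\ra=0,\qquad w(0)=0 .
\end{equation}
This is possible while $w$ is small and $c$ is bounded. Indeed, the implicit function theorem expresses $(\theta,y)$ as a $C^1$ function of $t$ and of $\Gamma Z_1,\Gamma Z_2\in L^2$. Then \eqref{Zn} is a Volterra equation for $\Gamma Z_n$ with locally Lipschitz right side. The resulting $\theta,y$ are $C^1$ for $t\ge0$. Define
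$$b(T)=a^2+\sup_{0\le t\le T}\big(\|w(t)\|_{H^1}+|\alpha(t)|+|\beta(t)|\big).$$
The proposition rests on the following lemma, whose proof we defer.

\begin{lemma}\label{step}
We have $b(0)\lesssim a^2$. Suppose $0\le t_1\le T\le T_a$ and $b(T)\le a$. Then
$$b(T)\lesssim b(t_1)+\big(a+a|T-t_1|^{1/2}\big)^{1/2}\,b(T).$$
Moreover, on $[0,T]$ we have $\|Z\|_\infty\lesssim1$, and $Z=O(a)$ on each compact set.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{accel}]
On a step of length $\delta a^{-2}$, with $\delta$ small and independent of $a$, the lemma gives $b(T)\lesssim b(t_1)$. At most $1+1/\delta$ steps cover $[0,T_a]$. So $b(T)\le a$ implies $b(T)\lesssim a^2$. By continuity, for small $a$ the decomposition exists up to $T_a$ and $b(T_a)\lesssim a^2$.

By \eqref{zeta}, $c(T_a)\to v$. Also $\la Z+w,Q\ra\to0$ uniformly in time, so
$$\|Z(t)+w(t)\|_2^2=M(u)-M(Q)+o(1)\qquad(0\le t\le T_a).$$
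Comparing $t=0$ with $t=T_a$ gives $\|u(T_a)-\Gamma(T_a)Q\|_2^2=\|z(0)\|_2^2+o(1)$. Both bounds now follow from \eqref{fuel}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
Write $b=b(T)$, so that $a^2\le b\le a$ and $T\le a^{-2}$. By \eqref{zeta}, $c=N\log(t_0\nu)+O(a)$ stays within $O(a)$ of $[0,v]$. From $\cD(Q+Z+w)+F(Q+Z+w)=0$ we obtain
\begin{gather}
iw_t=S'(Q+w)+(i\alpha\p_x+\beta)(Q+w)+\dot cxw-G,\label{w}\\
G=\cD Z-\dot cxQ+F(Q+w+Z)-F(Q+w).\notag
\end{gather}
A forcing of size $a^2b$ is harmless over a time $a^{-2}$. We will see that $G$ has size $ab$, but that its leading part oscillates. Put $\zeta_n=|\zeta|(\zeta/|\zeta|)^n$.

\begin{claim}\label{forcing}
The bounds on $Z$ in the lemma hold, and
$$G=G_1+G_2+G_3,\qquad G_2=D^2F(Q)(w,\psi_1),\qquad \|\la x\ra G_3\|_{H^1}\lesssim a^2b .$$
Here $G_1$ is a finite sum of terms
$$\zeta_n(t)q(t)K(x)\quad\text{or}\quad\zeta_n(t)\int_0^\infty q(t-\tau)K(\tau,x)\,d\tau,$$
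where $n\in\{\pm1,\pm3\}$ and $q\in\{\alpha,\beta,\nu\}$. The kernels $K$ are independent of $a$, and decrease rapidly in $(\tau,x)$ with all their $x$-derivatives.
\end{claim}

\begin{proof}
We first bound $Z$ on the whole line. The dispersive estimate gives $\|Z_2\|_\infty\lesssim a^2t_0^{1/2}=a$. The integrand in \eqref{Zn} for $n=1$ is $O(a|t-t'|^{-1/2})$ uniformly in $\kappa$, since $\|k_1\|_1$ is bounded uniformly in $\kappa$. By non-stationary phase it is $O_\kappa(a\la t-t'\ra^{-2})$ at the point $x$, unless for one of the two signs
$$|x-y(t')-(c(t')\pm N)(t-t')|\le2\kappa t_0 .$$
The $t'$-derivative of the expression inside the absolute value is $\pm N-\alpha-\dot c(t')(t-t')$, of modulus at least $N/2$. So the exceptional $t'$ have measure $O(\kappa t_0)$, and $\|Z\|_\infty\le O(\kappa^{1/2})+O_\kappa(a)$. Let $F(u)=0$ for $|u|\le3\rho_0$. We fix $\kappa$ so that $\|Z\|_\infty\le\rho_0$ for small $a$.

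Next we expand $Z_n$ on compact sets. By Galilean invariance and \eqref{zeta}, the contribution of $t'=t-\tau$ to $Z_n(t,x)$ is
$$i\zeta(t)^ne^{i\tau N_n^2/2}\,(1+\nu\tau)^{-n/2}e^{i(\vartheta+c_*x)}\,(e^{i\tau\p_x^2/2}k_n)(x-y_*),$$
where $\nu=\nu(t)$, $c_*=c(t')-c(t)$ and $y_*=y(t')+c(t')\tau-y(t)$. Up to errors $O(a^2b\la\tau\ra^3)$,
$$c_*=-N\nu\tau,\qquad y_*=-\int_{t'}^t\alpha-\tfrac12N\nu\tau^2,\qquad \vartheta=-\int_{t'}^t\big(\beta+n(N\alpha-\beta)\big).$$
Also $|y_*|\le(v+1)\tau\le N\tau/2$. On the region $|x|\le N\tau/2+O(1)$, the function $e^{i\tau\p_x^2/2}k_n$ and its derivatives decrease rapidly in $\tau$. We may therefore apply Taylor's formula under the integral. Since $b^2\le ab$, we find in $C^1$ on compact sets that
\begin{align*}
Z_1&=\zeta o_1+\zeta\int_0^\infty\big(\alpha(t-\tau)K_1(\tau,x)+\beta(t-\tau)K_2(\tau,x)\big)d\tau+\zeta\nu K_3(x)+O(a^2b),\\
Z_2&=\zeta^2o_2+O(a^2b),
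\end{align*}
with $K_j$ smooth and rapidly decreasing in $\tau$. With \eqref{inc}, this gives $Z-\Psi=O(ab)$ on compact sets. It also shows that $\cV(Z-\Psi)$ has the form $G_1+G_3$.

Finally, $\cD Z=\cD\Psi^{\rm loc}-\zeta k_1-\zeta^2k_2$, while $(i\p_t^0+\frac12\p_x^2-\frac12)(\zeta^no_n)=-\zeta^nk_n$. So \eqref{Psi} and \eqref{zeta} give
\begin{multline*}
G=\big[i(\p_t-\p_t^0)-\cM\big]\Psi^{\rm loc}+\alpha\nu xQ\\
+\Big\{F(Q+w+Z)-F(Q+w)-\cV\Psi-\tfrac12D^2F(Q)(\psi_1,\psi_1)\Big\}.
\end{multline*}
By \eqref{zeta}, the first line has the form $G_1+G_3$. The expression in braces vanishes outside the compact set $\{Q\ge\rho_0\}$. By Taylor's formula it equals
$$\cV(Z-\Psi)+G_2+(\text{a homogeneous cubic in }\zeta,\bar\zeta)+O_{H^1}(a^2b).$$
Each cubic monomial equals $A^2\nu\zeta_n$ with $n\in\{\pm1,\pm3\}$. The claim follows.
\end{proof}

Pair the equation for $w_t$ with $Q'$ and with $iQ$. Since $L(iQ')=2iV_2Q'$ and $LQ=-2V_2Q$, we get
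\begin{equation}\label{mod}
\alpha=\alpha_1(w)+O(ab),\qquad\beta=\beta_1(w)+O(ab),
\end{equation}
where $\alpha_1(w)=-2\la w,iV_2Q'\ra/\|Q'\|_2^2$ and $\beta_1(w)=2\la w,V_2Q\ra/\|Q\|_2^2$. At $t=0$ we have $w=0$ and the past motion is prescribed. There the same computation needs no hypothesis on $b$, and gives $|\alpha|+|\beta|\lesssim a(|\alpha|+|\beta|)+a^3$. Hence $b(0)\lesssim a^2$.

To exploit the oscillation of $G$, we must show that near the soliton $w$ does not oscillate at the same rate. Call a function $q(t,x)$ on $\R^2$ \emph{slow} if $|q|\lesssim b$ and there is $q_0$ with time frequencies in $[-\Omega/4,\Omega/4]$ such that
$$|q_0|\lesssim b,\qquad \iint|q-q_0|^2m(x)\,dx\,dt\lesssim b^2 .$$
For a function of size $b$ on $[0,T]$, the trivial bound for this integral would be $a^{-2}b^2$.

\begin{claim}\label{smooth}
The functions $w,\alpha,\beta,\nu$, extended by zero outside $[0,T]$, are slow.
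\end{claim}

\begin{proof}
Let $\varphi(t)$ be real and even, with $\hat\varphi$ a dilate of a fixed bump function, equal to $1$ on $[-\Omega/8,\Omega/8]$ and supported in $[-\Omega/4,\Omega/4]$. Write $q^\sharp=q-\varphi*_tq$. The function $\nu$ is slow because $\nu\lesssim a^2$ and $\dot\nu\lesssim a^4$. Any function of size $ab$ on $[0,T]$ is slow, with $q_0=0$. By \eqref{mod}, it remains to treat $w$.

We may assume $T\ge2$. Let $w_1$ be $w$ times a smooth time cutoff, supported in $[0,T]$ and equal to $1$ on $[1,T-1]$. It suffices to bound $w_1^\sharp$ by $O(b)$ in $L^2(m\,dx\,dt)$. From \eqref{w}, \eqref{mod} and Claim \ref{forcing},
$$\cD w=\cK w+h,\qquad \cK w=-\cV w+i\alpha_1(w)Q'+\beta_1(w)Q,\qquad \|\la x\ra h\|_2\lesssim ab .$$
The operator $\cK$ commutes with $\sharp$, and (A) gives $\|\cK w\|_{L^2(dx/m)}\le C\|w\|_{L^2(m\,dx)}$.

We pass to a frame in which the free operator has slowly varying coefficients. Let $\tilde y=\int_0^t\alpha$ and $\tilde\theta=\int_0^t(\beta+c\alpha)$, and let $\tilde\Gamma$ be the frame with parameters $(\tilde\theta,\tilde y,c)$. On $[0,T]$,
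$$\tilde\Gamma\cD\tilde\Gamma^{-1}=\tilde\cD:=i\p_t+\tfrac12(\p_x-ic)^2-\tfrac12 .$$
Extend the three parameters as constants outside $[0,T]$. Their derivatives are $O(a)$, and $\dot c=O(a^2)$. Let $\|\cdot\|_m$ and $\|\cdot\|_{1/m}$ be the space-time $L^2$ norms with weights $m(x-\tilde y(t))^{\pm1}$, and put $W=(\tilde\Gamma w_1)^\sharp$.

Commuting $\sharp$ with $\tilde\Gamma$ produces a factor $a$, and at worst one derivative or one factor of $x$. We have $x^2m\lesssim1$, the function $\cK w$ is localized and $O(b)$ in $H^1$, and $abT^{1/2}\le b$. Consequently $\|W-\tilde\Gamma w_1^\sharp\|_m\lesssim b$, and
\begin{equation}\label{W}
\tilde\cD W=H_1+H_2,\qquad \|H_1\|_{1/m}\le C\|W\|_m+O(b),\qquad \|H_2\|_{L^1_tL^2_x\cap L^2_{t,x}}\lesssim b .
\end{equation}
Here $H_1$ comes from $\cK w+h$. The term $H_2$ comes from the time cutoff and from the commutator of $\sharp$ with $\tilde\cD$. That commutator is $O(a^2b)$ in $L^2_x$, and decreases rapidly away from $[0,T]$.

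Let $\lambda$ be small, with $4r\le\lambda$. Take a smooth partition $1=\Pi_-+\Pi_0+\Pi_+$ of spatial frequencies at scale $\lambda N\ge1$, with $\Pi_0$ supported in $|\xi|\le2\lambda N$ and $\Pi_\pm$ in $\pm\xi\ge\lambda N$. These operators are bounded on $L^2$, and their kernels decrease rapidly for $|x|\ge1$. By \eqref{m}, they have norm at most $C$ on both weighted spaces.

The time frequencies of $W$ have size at least $\Omega/8$. On such functions $\p_t$ is inverted by convolution with a bounded kernel, rapidly decreasing at scale $1/\Omega$. Since $|c|+1\le\lambda N$, \eqref{W} gives
\begin{equation}\label{low}
\|\Pi_0W\|_m\le CN^{-2}\|\p_t\Pi_0W\|_m\le C\lambda^2\|W\|_m+O(b).
\end{equation}

For $Y=\Pi_+W$ we use Kato's local smoothing argument \cite{Ka}. Let $\eta$ be an $L^2$-normalized dilate of a fixed real Schwartz function, with $\hat\eta$ supported in $|\xi|\le\lambda N/2$. Then $m_1=m*\eta^2$ satisfies $m/C\le m_1\le Cm$. For each $x'$, the function $\eta(\cdot-x')Y$ has frequencies at least $\lambda N/2$, so
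$$\int\eta(x-x')^2\im(\bar YY_x)\,dx\ge\frac{\lambda N}2\int\eta(x-x')^2|Y|^2dx .$$
The same inequality then holds with the weight $m_1(x-\tilde y)$. Let $m_2(x)=\int_{-\infty}^xm_1\le CrN$. We have
\begin{multline*}
\frac d{dt}\int m_2(x-\tilde y)|Y|^2=\int m_1(x-\tilde y)\big(\im(\bar YY_x)-(c+\alpha)|Y|^2\big)\\
+2\im\int m_2(x-\tilde y)\bar Y\,\Pi_+(H_1+H_2).
\end{multline*}
Integrate over $t\in\R$, using $|c|+|\alpha|\le\lambda N/4$ and $\|Y\|_{L^\infty_tL^2_x}\lesssim b$. The result is
$$\lambda N\|Y\|_m^2\le CrN\|Y\|_m\|H_1\|_{1/m}+O(b^2).$$
The argument for $\Pi_-W$ is symmetric. Together with \eqref{W} and \eqref{low}, this yields
$$\|W\|_m\le C(\lambda^2+r/\lambda)\|W\|_m+O(b).$$
Choosing first $\lambda$ and then $r$ small in terms of $C$, we obtain $\|W\|_m\lesssim b$.
\end{proof}

\begin{claim}\label{osc}
Let $q,\tilde q$ be slow, $n\in\{\pm1,\pm3\}$, and let $I\subset[0,T]$ be an interval. Uniformly in $\tau$,
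$$\int m(x)\Big|\int_I\zeta_n(t)q(t-\tau,x)\tilde q(t,x)\,dt\Big|dx\lesssim(a+a|I|^{1/2})b^2 .$$
In particular, one may take $\tilde q\equiv b$.
\end{claim}

\begin{proof}
By Cauchy--Schwarz, replacing $q,\tilde q$ by $q_0,\tilde q_0$ costs $O(a|I|^{1/2}b^2)$. The product $q_0(t-\tau)\tilde q_0(t)$ has time frequencies in $[-\Omega/2,\Omega/2]$. It therefore equals $\p_tJ-in\Omega J$ for some $J$ with $|J|\lesssim b^2$. By \eqref{zeta}, $\dot\zeta_n+in\Omega\zeta_n=O(a^2)$. An integration by parts bounds the remaining integral by $O(ab^2+a^2|I|b^2)$, and $a^2|I|\le a|I|^{1/2}$.
\end{proof}

We can now estimate the increments of
$$\Lambda=S(Q+w)-S(Q),\qquad \mu=M(Q+w)-M(Q)=2\la w,Q\ra+\|w\|_2^2 .$$
Both functionals are invariant under translations and phase rotations. So the terms with $\alpha$ and $\beta$ in \eqref{w} do not contribute to their derivatives. An integration by parts gives $\la S'(Q+w),ixw\ra=O(b^2)$. Using Claim \ref{forcing} and $b\le a$, we find
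\begin{align*}
\dot\mu&=2\la Q,i(G_1+G_2)\ra+O(a^2b),\\
\dot\Lambda&=\la w,L(iG_1)\ra+\la S'(Q+w),iG_2\ra+O(a^2b^2).
\end{align*}
The last pairing contains derivatives of $w$, which we remove with a correction term. By \eqref{w} and the symmetry of $D^2F$,
\begin{multline*}
\la S'(Q+w),iG_2\ra=\frac12\frac d{dt}\la G_2,w\ra-\frac12\la D^2F(Q)(w,\p_t^0\psi_1),w\ra\\
-\la G_2,\alpha Q'-i\beta Q\ra+O(a^2b^2),
\end{multline*}
and $\la G_2,w\ra=O(ab^2)$. Every other explicit term in $\dot\mu$ and $\dot\Lambda$ is a factor $\zeta_n$ times one, respectively two, slow functions, integrated against a kernel bounded by $O(\la\tau\ra^{-2}m(x))$. Claim \ref{osc} therefore gives, for $t_1\le t\le T$,
$$|\Lambda(t)-\Lambda(t_1)|+b\,|\mu(t)-\mu(t_1)|\lesssim\big(a+a|T-t_1|^{1/2}\big)b^2 .$$
By \eqref{coer} and \eqref{dec}, $\|w\|_{H^1}^2\sim|\Lambda|+\mu^2$. Together with \eqref{mod}, this proves the lemma.
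\end{proof}

\section{Final Proof of the Main Theorem}

We still need nonlinearities for which $|R|$ stays bounded below as $N\to\infty$.

\begin{lemma}\label{grating}
Let $P_*\in\mathcal B$ be such that $F_*=F_{P_*}$ is smooth and vanishes near $0$, and let $v>0$. There is $C_0$, depending only on $P_*$, with the following property. For every sufficiently small $r>0$, and all $N$ large in terms of $r$ and $v$, there is $P\in\mathcal B$ satisfying {\rm(A)} with
$$\|P-P_*\|_\cX\le C_0r,\qquad |R|\ge r .$$
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
For an integer $k\ge3$ and a rational $v>0$, let $\mathcal O_{k,v}$ be the set of $P\in\mathcal B$ for which some Schwartz datum $u_0$ and some $t>0$ satisfy
$$\|u_0-Q_P\|_{H^{1/2-1/k}}<1/k,\qquad \dist_{L^2}(u(t),e^{ivx}\Sigma_P)<1/k .$$
This set is open, because $Q_P$ and $u(t)$ depend continuously on $P$.

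The functions $P_*$ of Lemma \ref{grating} are dense in $\mathcal B$. Indeed, cutting $F_P$ off smoothly on $[0,\delta]$ changes it in $\cX$ by at most a constant times
$$\sup_{[0,\delta]}|F_P'|+\int_0^\delta F_P^*\frac{dy}y+F_P^*(\delta)\log\frac1\delta .$$
The last term is at most $2\int_\delta^{\sqrt\delta}F_P^*\,dy/y$, so all three terms tend to zero with $\delta$. One then approximates in $C^1$ by smooth functions away from $0$.

Fix such a $P_*$ and a small $r$, and let $N\to\infty$ in Lemma \ref{grating}. With $s=\frac12-\frac1k$, the bound in Proposition \ref{accel} is at most $C(v+1)r^{-2}N^{-2/k}$, which tends to $0$. Hence $\mathcal O_{k,v}$ contains points within $C_0r$ of $P_*$, and so it is dense.

By Baire's theorem, the intersection of all the sets $\mathcal O_{k,v}$ is a dense $G_\delta$ in $\mathcal B$. Its elements satisfy the conclusion for rational $v>0$. Approximation and the reflection $x\mapsto-x$ give all $v\in\R$. For $v\ne0$ the set $e^{ivx}\Sigma_P$ is at positive $L^2$ distance from $\Sigma_P$, so $\Sigma_P$ is unstable.
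\end{proof}

\begin{proof}[Proof of Lemma \ref{grating}]
Here all constants depend only on $P_*$. We prescribe the soliton and read off the nonlinearity. For large $|x|$, $Q_*=Q_{P_*}$ is a multiple of $e^{-|x|}$. Fix a real $\chi_1\in C_c^\infty(1,2)$ with $\int\chi_1=1$, and set
$$Q=Q_*(1+q),\qquad q(x)=rN^{-4}\chi_1(|x|/N^2)\sin(2N|x|).$$
For large $N$ we still have $Q'<0$ on $(0,\infty)$. Define $F(Q(x))=\frac12(Q-Q'')(x)$ for $N^2\le x\le2N^2$, and $F=F_*$ at all other amplitudes. Then $F$ is smooth and vanishes near $0$, and $Q$ solves \eqref{ode}. For $N^2\le x\le2N^2$ we have $F_*(Q)=0$ and
\begin{align*}
f(Q^2)&=\frac{2q'-q''}{2(1+q)}=O(rN^{-2}),\\
F'(Q)&=\frac{q'''-3q''+2q'}{2(1+q-q')}=-\frac{4r}N\chi_1(x/N^2)\cos(2Nx)+O(rN^{-2}).
\end{align*}
The difference $F-F_*$ vanishes below the amplitude $Q(2N^2)\sim e^{-2N^2}$. Therefore
$$\|F-F_*\|_\cX\lesssim r/N+rN^{-2}\cdot N^2\lesssim r .$$
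So $F=F_P$ with $P\in\mathcal B$ when $r$ is small. By the uniqueness in Lemma \ref{ground}, $Q=Q_P$ for large $N$. The formulas above give (A), with $C_0$ independent of $r$ and $N$. Since $V_1$ is even, they also give
$$\int e^{2iNx}V_1\,dx=-\frac{4r}N\int_0^\infty\chi_1(x/N^2)\cos^2(2Nx)\,dx+O(1)=-2rN+O(1).$$
By \eqref{born}, $R=-2ir+O(r^2+N^{-1})$. Thus $|R|\ge r$ for small $r$ and large $N$.
\end{proof}

\section{Data of Bounded Variance}

We now prove Theorem \ref{stable}. The dimension is arbitrary, and the notation of Sections 3--5 is no longer in force. Constants may depend on $F$, $s$, $R_0$ and a bound for the mass.

We first note that, on bounded time intervals, the flow is continuous on $H^s$ and bounded on bounded sets. This follows by nonlinear interpolation \cite{Ta}. Compare $u$ with the solution whose datum is the frequency truncation $\Pi_{\le N}u_0$. The $L^2$ Lipschitz bound and conservation of energy give
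$$\|\Pi_{>N}u(t)\|_2\lesssim\|\Pi_{>N}u_0\|_2+N^{-1}(1+\|\Pi_{\le N}u_0\|_{H^1}).$$
For $0<s<1$, multiply by $N^s$ and square-sum over dyadic $N$. This gives boundedness, and also uniformly small tails on compact sets of data, hence continuity. We may therefore assume $u_0\in H^1$, as long as no constant depends on $\|u_0\|_{H^1}$. By time reversal we consider only $t>0$.

Put $D=\nabla-ix/t$ and $\varpi(\rho)=\rho f(\rho)-g(\rho)$, and define
$$H(t)=E(e^{-i|x|^2/2t}u)=\int\tfrac12|Du|^2-g(|u|^2),\qquad \sigma_{jk}=\re(\overline{D_ju}\,D_ku)-\delta_{jk}\varpi(|u|^2).$$
The pseudoconformal law \cite{GV} has the two forms
\begin{equation}\label{pc}
H'=-\frac1t\int\operatorname{tr}\sigma\,dx,\qquad t^2H(t)=\tfrac12\|xu_0\|_2^2+\int_0^t t'\!\int(d\,\varpi-2g)(|u|^2)\,dx\,dt'.
\end{equation}
By the Strichartz bounds on unit intervals, the second form gives $H(t)\lesssim1$ for $t\ge1$. By the Gagliardo--Nirenberg inequality, $|H(t)|+\|Du(t)\|_2\lesssim1$ for $t\ge1$.

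Let $\Phi(\xi)=|\xi|^2\la\xi\ra^{2s-2}$ and $A(t)=\int\Phi(x/t)|u|^2dx$. The local conservation laws give
\begin{equation}\label{vir}
\begin{aligned}
(tA)'&=A+\int\nabla\Phi(x/t)\cdot\im(\bar uDu)\,dx=A+O(A^{1/2}),\\
(tA)''&=\frac1t\int\sum_{j,k}(\p_j\p_k\Phi)(x/t)\,\sigma_{jk}\,dx+O(t^{-3}).
\end{aligned}
\end{equation}
The quantity $A$ controls the $H^s$ norm, because for $t\ge1$ and any $h$,
\begin{equation}\label{equiv}
\|h\|_{H^s}+\|Dh\|_2\sim\|\la x/t\ra^sh\|_2+\|Dh\|_2 .
\end{equation}
To see this, split $h$ by a smooth partition of unity into pieces $h_n=\chi(x/t-n)h$, $n\in\mathbb Z^d$. Then $\|h\|_{H^s}^2\sim\sum\|h_n\|_{H^s}^2$ and $\sum\|(\nabla-in)h_n\|_2^2\lesssim\|h\|_2^2+\|Dh\|_2^2$. Now use $|\la\xi\ra^s-\la n\ra^s|\le|\xi-n|$.

The stress $\sigma$ has no sign for a focusing equation. The key fact is that it is almost nonnegative on average.

\begin{lemma}\label{pressure}
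Let $e$ be a unit vector, and let $\psi\ge1$ be smooth and bounded, with bounded derivatives. For $100\le T\le t_1\le t_2\le2T$,
$$\int_{t_1}^{t_2}\!\!\int\psi(x/t)\,\sigma(e,e)\,dx\frac{dt}t\ge-C_\psi\,\epsilon(T),\qquad \epsilon(T)=F^*(T^{-1/32})+T^{-1/(8d)}.$$
\end{lemma}

Granting the lemma, we finish the proof.

\begin{proof}[Proof of Theorem \ref{stable}]
By \eqref{H}, $\bar\epsilon(T)=\sum_{j\ge0}\epsilon(2^jT)$ is finite and tends to $0$ as $T\to\infty$. Let $e$ range over the vectors $e_j$ and $(e_j\pm e_k)/\sqrt2$, $j<k$. The matrices $e\otimes e$ sum to $d$ times the identity, and they span the symmetric matrices. So $\nabla^2\Phi=\sum_e\psi_e\,e\otimes e$, with $\psi_e$ smooth and bounded with all derivatives. Apply the lemma with $\psi=C_1\pm\psi_e$ for a large $C_1$, and sum over $e$ and over dyadic intervals. By \eqref{pc} and \eqref{vir}, for $t\ge T\ge100$,
\begin{equation}\label{mono}
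|(tA)'(t)-(tA)'(T)|\le C_1d\,\big(H(T)-H(t)\big)+C\bar\epsilon(T).
\end{equation}

For (1), take $T=100$. Then $A(T)\lesssim1$ by \eqref{equiv}, so $(tA)'\lesssim1$ for all $t\ge T$. Hence $A\lesssim1$, and \eqref{equiv} bounds the $H^s$ norm.

For (2), suppose $\dist_{H^s}(u_n(0),\Sigma)\to0$ and $\|xu_n(0)\|_2\le R_0$, and let $t_n>0$. We must show that $\dist_{H^s}(u_n(t_n),\Sigma)\to0$ along a subsequence. By (C) and the variance bound, we may assume that $u_n(0)\to Q\in\Sigma$ in $H^s$, with $\|xQ\|_2\le R_0$. The solution with datum $Q$ is $e^{i\omega t}Q$. By continuity of the flow, we may assume $t_n\to\infty$.

For fixed $T$, the double integral in \eqref{pc} and the term $\int g(|u_n(T)|^2)$ converge to their values for $e^{i\omega t}Q$. Also $Du_n(T)$ converges weakly to $e^{i\omega T}DQ$. Therefore
$$\limsup_n\|D(u_n(T)-e^{i\omega T}Q)\|_2\le R_0/T .$$
Write $o_T(1)$ for quantities tending to $0$ as $T\to\infty$. It follows that $\limsup_nH_n(T)\le E_0+o_T(1)$ and, by \eqref{equiv}, that $\limsup_nA_n(T)=o_T(1)$. On the other hand, (C) implies $\liminf_n\inf_tH_n(t)\ge E_0$. Inserting these facts in \eqref{mono} and \eqref{vir} gives
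$$\limsup_n\sup_{t\ge T}H_n(t)\le E_0+o_T(1),\qquad \limsup_n\sup_{t\ge T}|(tA_n)'|=o_T(1).$$
Hence $H_n(t_n)\to E_0$ and $A_n(t_n)\to0$.

By (C), along a subsequence there are $y_n$ and $\tilde Q\in\Sigma$ with
$$\|e^{-i|x|^2/2t_n}u_n(t_n)-\tilde Q(\cdot-y_n)\|_{H^1}\to0 .$$
Since $A_n(t_n)\to0$, we have $y_n/t_n\to0$. For $\phi\in C_c^\infty$, \eqref{equiv} and the bound $\la\xi\ra^{2s}\lesssim1+\Phi(\xi)$ give
$$\limsup_n\|u_n(t_n)-e^{i|x|^2/2t_n}\phi(\cdot-y_n)\|_{H^s}\lesssim\|\tilde Q-\phi\|_{H^1}.$$
Here $e^{i|x|^2/2t_n}$ may be replaced by the constant $e^{i|y_n|^2/2t_n}$, with an error tending to zero in $H^1$. Letting $\phi\to\tilde Q$ proves (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{pressure}]
We may take $e=e_1$. Put $\lambda=t/T$, $X=x/\lambda$, $\tau=T-T^2/t$, and $u=\lambda^{-d/2}e^{i|x|^2/2t}U(\tau,X)$. For $-2\le\tau\le T/2+3$ we have $\lambda\sim1$, $\|U\|_{H^1}\lesssim1$ and
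$$iU_\tau+\tfrac12\Delta U+\lambda^2f(\lambda^{-d}|U|^2)U=0 .$$
The stress of $U$ is
$$\tilde\sigma_{jk}=\lambda^{d+2}\sigma_{jk}=\re(\p_j\bar U\p_kU)-\delta_{jk}\lambda^{d+2}\varpi(\lambda^{-d}|U|^2).$$
For a weight $\eta(X)$,
\begin{equation}\label{vir2}
\frac{d^2}{d\tau^2}\int\eta|U|^2=\int\sum_{j,k}\p_j\p_k\eta\;\tilde\sigma_{jk}-\frac14\int\Delta^2\eta\,|U|^2 .
\end{equation}
Set $I(\tau)=\int\psi(X/T)\tilde\sigma_{11}\,dX=O(1)$. The integral in the lemma is $\int_{\tau_1}^{\tau_2}I\,d\tau/(\lambda T)$.

Let $h=T^{1/8}$ and $\ell=h^2$. Let $\eta_0$ be the convolution of $\frac12\dist(\cdot,\ell\mathbb Z)^2$ with a standard mollifier $\varphi_h\ge0$ supported in $[-h,h]$. Then
$$\eta_0''=1-\ell\sum_{j\in\mathbb Z}\varphi_h(\cdot-\ell/2-j\ell).$$
So $0\le1-\eta_0''\lesssim h$ and $|\eta_0''''|\lesssim1/h$. Define
$$J_y(\tau)=\int_\tau^{\tau+1}\!\!\int\psi(X/T)\,\eta_0(X_1-y)\,|U|^2dX\,d\tau',\qquad J(\tau)=\min_yJ_y(\tau).$$
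Then $0\le J\lesssim\ell^2$. Let $\mathcal W_y(\rho)$ be the set where $X_1-y$ is within $\rho$ of $\ell/2+\ell\mathbb Z$, and put $\bar I(\tau)=\int_\tau^{\tau+1}I$. In \eqref{vir2}, terms with a derivative on $\psi(X/T)$ are $O(\ell^2/T)$. Discarding the nonpositive term $-\psi(1-\eta_0'')|\p_1U|^2$, we get
\begin{equation}\label{J}
J_y''(\tau)\le\bar I(\tau)+Ch\int_\tau^{\tau+1}\!\!\int_{\mathcal W_y(h)}|\varpi(\lambda^{-d}|U|^2)|+\frac Ch .
\end{equation}

Fix $\tau$, and let $y$ attain the minimum. We show that $\mathcal W_y$ then carries little mass. The second difference of $\eta_0$ with step $6h$ is
$$\int_{-6h}^{6h}(6h-|x'|)\,\eta_0''(X_1-y+x')\,dx'\le36h^2-3h\ell\,\mathbf 1_{\mathcal W_y(2h)}(X).$$
Since $J_{y+6h}+J_{y-6h}-2J_y\ge0$ at time $\tau$, it follows that
$$\int_\tau^{\tau+1}\!\!\int_{\mathcal W_y(2h)}|U|^2\lesssim h/\ell=1/h .$$
Let $\chi$ be a cutoff at scale $h$, equal to $1$ on $\mathcal W_y(h)$ and supported in $\mathcal W_y(2h)$. At some time in $[\tau,\tau+1]$ we have $\|\chi U\|_2\lesssim h^{-1/2}$. The function $\chi U$ solves a linear Schr\"odinger equation with a source of size $O(1/h)$ in $L^2_X$. Its potential is $O(1+|U|^{4/d})$, which is bounded in $L^\infty+L^{(d+2)/2}$ on this slab. Strichartz estimates, on a bounded number of subintervals, give $\|\chi U\|_{L^{2+4/d}}\lesssim h^{-1/2}$ on the slab. Splitting according to the size of $|U|$,
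$$|\varpi(\lambda^{-d}|U|^2)|\lesssim F^*(h^{-1/4})|U|^2+h^{1/d}|U|^{2+4/d}.$$
Thus \eqref{J} becomes $J_y''(\tau)\le\bar I(\tau)+C\epsilon(T)$.

At every point, then, the continuous function $J$ is touched from above by a $C^2$ function whose second derivative there is at most $\bar I+C\epsilon(T)$. So $J$ minus a second primitive of $\bar I+C\epsilon(T)$ is concave. That is, $J''\le\bar I+C\epsilon(T)$ in the sense of distributions.

Test this against $\vartheta=\vartheta_0/(\lambda T)$, where $\vartheta_0\ge0$ is a cutoff equal to $1$ on $[\tau_1,\tau_2]$ and supported in $[\tau_1-1,\tau_2+1]$. Since $1/\lambda=1-\tau/T$, we have $\int\vartheta\lesssim1$ and $\int|\vartheta'|+|\vartheta''|\lesssim1/T$. We conclude that
$$\int_{\tau_1}^{\tau_2}I\,\frac{d\tau}{\lambda T}=\int\vartheta\bar I\,d\tau+O(1/T)\ge-C\epsilon(T)-C\ell^2/T .$$
As $\ell^2/T=T^{-1/2}\le\epsilon(T)$, this proves the lemma, and with it Theorem \ref{stable}.
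\end{proof}

\end{document}
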